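\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newenvironment{proof}{\noindent{\bf Proof}:}{\vskip 5mm }
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{cor}[proposition]{Corollary}
\newcommand{\sr}{\rightarrow}
\newcommand{\zz}{{\bf Z}}
\newcommand{\rr}{{\bf R}}
\newcommand{\A}{{\bf A}}
\newcommand{\af}{{\bf A}^1}
\newcommand{\gm}{{\bf G}_m}
\newcommand{\D}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\wt}{\widetilde}
\numberwithin{equation}{subsection}
\begin{document}
\begin{center}
{\Large\bf Singular homology of proper arithmetic schemes}\\
\vskip 4mm
{\em Claude. Autonomous unpublished manuscript}
\end{center}
\vskip 4mm
\tableofcontents

\subsection{Introduction}
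Let $S$ be the spectrum of a Dedekind domain of dimension one and
$\D^n$ the algebraic $n$-simplex over $S$. For a scheme $X$ of finite
type over $S$ let $C_n(X)$ be the free abelian group on the integral
closed subschemes of $X\times_S\D^n$ which are finite over $\D^n$ and
whose image is a divisor meeting all faces properly. The homology
groups $h_n(X)$ of $C_*(X)$ are the singular homology groups of
Schmidt \cite{Schmidt}. They are the arithmetic counterpart of Suslin
homology, and $h_0$ is the source of the reciprocity map in tame class
field theory. The complex $C_*(X)$ is contained in Bloch's complex
$z_0(X,*)$. We prove that for every proper $X$ this inclusion induces
isomorphisms
$$h_n(X)\cong CH_0(X,n),\qquad n\ge 0.$$
The scheme $X$ need not be regular, flat or projective, and no prime
is inverted. As consequences we obtain exact sequences for the
singular homology of proper schemes, associated with abstract blow-ups
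and with open subsets of $S$.

Over a Dedekind base the comparison was known for $n=0$ by
\cite{Schmidt} and, as far as we know, has been open in higher
degrees. The earlier results in all degrees concern schemes over a
field. Suslin \cite{Suslin} showed that the higher Chow groups of an
affine variety are computed by cycles equidimensional over the
simplex; see also \cite{KM} and \cite{Kai}. Friedlander and Voevodsky
passed from affine to quasi-projective varieties using resolution of
singularities (\cite{FV}, \cite[Prop. 4.2.9]{Vtri}). Over a perfect
field, Kelly \cite{Kelly} replaced resolution by alterations at the
cost of inverting the characteristic. Both of these extensions go
through the theory of presheaves with transfers over a field.

We deduce the comparison from a moving lemma, Theorem \ref{main},
which holds for cycles of any dimension on any separated scheme of
finite type over an affine noetherian base with a dimension
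function. It says that Bloch's complex is quasi-isomorphic to the
subcomplex of cycles with no excess fibers over the simplex. If $X$ is
not proper then for zero-cycles this subcomplex consists of
quasi-finite cycles and is in general larger than $C_*(X)$. We make no
claim about $h_n(X)$ in that case.

Section 2 shows that one may adjoin free parameters to the base. They
are removed by intersecting with the divisor of a quotient of monic
polynomials of consecutive degrees, a device used by Voevodsky in
\cite[\S 4]{Vcan}. Section 3 treats closures in toric
schemes. Proposition \ref{toric} is a form of the theorem on blow-ups
of faces due to Bloch \cite{Bloch} and Levine \cite{Levine}, for which
we give a short proof by valuations. In Section 4 we construct a
version of Bloch's subdivision of the simplex. The moving lemma is
proved in Section 5 by letting the center of the subdivision be a
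rational function on $X$. Moving the simplex by functions on $X$ is
Suslin's idea, and Kai \cite{Kai} carried it out by subdivisions for
affine $X$. On a proper scheme such functions have poles, and the main
point is to control the cycle along them. The use of forms of high
degree to make a bad set of parameters small goes back to Friedlander
and Lawson \cite{FL}.

From now on $S=Spec(R)$, where $R$ is noetherian and universally
catenary, and $\delta:S\sr\zz_{\ge 0}$ is a dimension function, i.e. a
function which drops by one under immediate specializations. For a
Dedekind domain we take $\delta=0$ at the closed points. Unless stated
otherwise, schemes are separated and of finite type over $S$, and
juxtaposition denotes the product over $S$. The support of a cycle $z$
is written $|z|$.

\subsection{Cycles with parameters}
For a point $y$ of a scheme $Y$ lying over $s\in S$ put
$\delta(y)=\delta(s)+trdeg(k(y)/k(s))$. This is a dimension function
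on $Y$; see the chapter on Chow homology in \cite{Stacks}, which also
contains the basic operations on cycles in this generality. For a
subset $Z\subset Y$ let $\delta(Z)$ be the supremum of $\delta$ on
$Z$. The dimension of a cycle is measured by $\delta$. We reserve the
symbol $\dim$ for constructible sets over a field, for cones, and for
the relative dimension of a face. Thus for constructible $Z$ one has
$\delta(Z)\le d$ if and only if $\dim Z_s\le d-\delta(s)$ for all
$s$. The following lemma is standard.
\begin{lemma}
\label{pull}
Let $\phi:Y\A^m\sr Y\A^n$ be a morphism over $Y$ and $z$ a cycle of
dimension $d+n$ on $Y\A^n$ such that $\delta(\phi^{-1}|z|)\le
d+m$. Then every component of $\phi^{-1}|z|$ has dimension $d+m$, and
the Tor formula defines a cycle $\phi^*z$ supported in
$\phi^{-1}|z|$. If $\psi:Y\A^l\sr Y\A^m$ is a morphism over $Y$ and
$\delta(\psi^{-1}\phi^{-1}|z|)\le d+l$, then
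$\psi^*\phi^*z=(\phi\psi)^*z$.
\end{lemma}
\begin{proof}
For an integral $Z\subset Y\A^n$ the scheme $\phi^{-1}(Z)$ is cut out
in $Z\A^m$ by the $n$ equations of the graph of $\phi$. This gives the
first assertion. The complex $L\phi^*{\cal O}_Z$ is computed by the
Koszul complex of these equations, and $\phi^*[Z]$ is the alternating
sum of the $(d+m)$-cycles of its homology sheaves. The Euler
characteristic of a Koszul complex on $n$ elements with homology of
finite length vanishes on a module of dimension less than $n$
(\cite[IV.A.3]{Serre}). Hence for any coherent sheaf $\cal M$
supported in $|z|$ the $(d+m)$-cycle of $L\phi^*{\cal M}$ is $\phi^*$
of the $(d+n)$-cycle of $\cal M$. Apply this observation to $\psi$ and
the homology sheaves of $L\phi^*{\cal O}_Z$, and use
$L\psi^*L\phi^*=L(\phi\psi)^*$.
\end{proof}
Fix an integer $r$. A {\em parameter space} is an affine space
$\La=\A^N$, $N\ge 0$. A closed subset $Z\subset X\La\D^n$ is {\em
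admissible} if
$$\delta(Z\cap X\La F)\le r+N+\dim F$$
for every face $F$ of $\D^n$, including $\D^n$ itself. The cycles of
dimension $r+N+n$ with admissible support form Bloch's simplicial
abelian group $z_{r+N}(X\La,n)$. We write $\partial_i$ for its face
maps and $d$ for their alternating sum. For $N=0$ its homology groups
are the groups $CH_r(X,n)$. Put
$$e(s)=\max(r-\delta(s),0).$$
\begin{definition}
\label{thin}
A closed subset $Z\subset X\La\D^n$ is {\rm thin} if there is a closed
subset $E\subset\La$ with $\delta(E)<N$ such that $\dim Z_{\xi}\le
e(s)$ for every $s\in S$ and every point $\xi$ of $(\La-E)\D^n$ over
$s$.
\end{definition}
For $N=0$ the set $E$ is necessarily empty. The cycles with thin
support form a simplicial subgroup $z_r^{th}(X,*)$ of $z_r(X,*)$. If
$S$ is the spectrum of a field, $\delta=0$ and $r\ge 0$, this is
Suslin's complex of equidimensional cycles. If $r\le 0$ it consists of
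the cycles which are quasi-finite over the simplex.

Suppose that $X$ is integral. Call a cycle in $z_{r+N}(X\La,n)$ {\em
negligible} if each of its components is thin or does not dominate
$X$. Let $Q(X,\La)$ be the quotient of $z_{r+N}(X\La,*)$ by the
simplicial subgroup of negligible cycles, and put $Q(X)=Q(X,\A^0)$.
\begin{proposition}
\label{inj}
The pull-back $Q(X)\sr Q(X,\La)$ is injective on homology.
\end{proposition}
\begin{proof}
It suffices to treat the pull-back along $p:\La'=\La\af\sr\La$. Suppose
that $p^*b=dw+a$ with $a$ negligible. Let $E\subset\La'$, with
$\delta(E)\le N$, be a closed subset as in Definition \ref{thin} for
all the thin components of $a$. Apply Lemma \ref{spec} below to the
set of generic points of $E$. We get $b=dw'+a'$. The closed set
$E'=p(E\cap D)$ satisfies $\delta(E')<N$. If $Z$ is a thin component
of $a$, then the fiber of $p(Z\cap XD\D^n)$ over a point of
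$(\La-E')\D^n$ is the image of finitely many fibers of $Z$ over points
of $(\La'-E)\D^n$. Hence $p(Z\cap XD\D^n)$ is thin. If $Z$ does not
dominate $X$ then neither does this set. Therefore $a'$ is negligible.
\end{proof}
\begin{lemma}
\label{spec}
Let $X$ be any scheme, $p:\La'=\La\af\sr\La$ the projection and $\Xi$
a finite set of points of $\La'$. Let $b\in z_{r+N}(X\La,n)$ and
suppose that $p^*b=dw+a$ in $z_{r+N+1}(X\La',*)$. Then there are a
closed subscheme $D\subset\La'$, finite over $\La$ and disjoint from
$\Xi$, and an equality $b=dw'+a'$ in $z_{r+N}(X\La,*)$ such that
$|a'|\subset p(|a|\cap XD\D^n)$.
\end{lemma}
\begin{proof}
For every component $Z$ of $w$ or $a$ and every face $F$, add to $\Xi$
the images of the generic points of $Z\cap X\La'F$. Regard the points
of $\Xi$ as prime ideals of ${\cal O}(\La)[v]$. In each of them which
contains a monic polynomial choose one, and let $h$ be the product of
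the chosen polynomials. Then
$$f_1=vh+1,\qquad f_2=v^2h+1$$
are monic and vanish at no point of $\Xi$. Let $D$ be the zero scheme
of $f_1f_2$. For a cycle $z$ with no component lying over $D$ put
$$\rho(z)=p_*(z\cdot div(f_2/f_1)).$$
The push-forward is defined since $D$ is finite over $\La$. By the
choice of $\Xi$ the divisor $D$ meets the components of $w$ and $a$,
and their intersections with the faces, properly. Hence $\rho(w)$ and
$\rho(a)$ have admissible support. Proper intersections with Cartier
divisors commute with each other and with finite push-forward, so
$d\rho(w)=\rho(dw)$. Finally $\rho(p^*b)=(\deg f_2-\deg f_1)b=b$. Take
$w'=\rho(w)$ and $a'=\rho(a)$.
\end{proof}

\subsection{Closures in toric schemes}
In this section a cone is a rational polyhedral cone contained in the
orthant $\rr^n_{\ge 0}$. For a cone $\sigma$ let
$$T_{\sigma}=Spec\,R[\sigma^{\vee}\cap\zz^n],\qquad
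O_{\sigma}=Spec\,R[\sigma^{\perp}\cap\zz^n]$$
be the affine toric scheme and its closed orbit. The latter is a torus
of relative dimension $n-\dim\sigma$. For a fan $\Sigma$ the schemes
$T_{\sigma}$ glue to a scheme $T_{\Sigma}\supset\gm^n$, which is the
disjoint union of the orbits $O_{\sigma}$. We denote the coordinates
on $\gm^n$ by $w=(w_1,\dots,w_n)$. The proof of the next result uses
Zariski's compactness argument, in the form for fans found in
\cite{EI}.
\begin{proposition}
\label{toric}
Let $Y$ be a scheme and $Z\subset Y\gm^n$ a closed subset. There is a
simplicial fan $\Sigma$ with support $\rr^n_{\ge 0}$ such that the
closure $\bar Z$ of $Z$ in $YT_{\Sigma}$ satisfies
$$\delta(\bar Z\cap YO_{\sigma})\le\delta(Z)-\dim\sigma$$
for all $\sigma\in\Sigma$.
\end{proposition}
\begin{proof}
For any cone $\sigma$ let $V_{\sigma}$ be the intersection of
$YO_{\sigma}$ with the closure of $Z$ in $YT_{\sigma}$. Call $\sigma$
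good if $\delta(V_{\sigma})\le\delta(Z)-\dim\sigma$. Let
$\tau\subset\sigma$ be a cone which lies in no proper face of
$\sigma$. Then $T_{\tau}\sr T_{\sigma}$ maps $O_{\tau}$ to
$O_{\sigma}$ with fibers of dimension $\dim\sigma-\dim\tau$, and it
maps $V_{\tau}$ into $V_{\sigma}$. So $\tau$ is good if $\sigma$
is. In particular any refinement of a fan of good cones consists of
good cones, and we may disregard the requirement that $\Sigma$ be
simplicial.

Let $\cal M$ be the set of submonoids $M\subset\zz^n$ which contain
the basis vectors and satisfy $M\cup(-M)=\zz^n$. It is a closed, hence
compact, subset of $\{0,1\}^{\zz^n}$. Put $M^{\times}=M\cap(-M)$. Each
$M\in{\cal M}$ is saturated, and a sum of elements of $M$ lies in
$M^{\times}$ only if all the summands do.

Let $I=-I$ be a finite subset of $\zz^n$ containing the basis
vectors. The hyperplanes $m^{\perp}$, $m\in I$, cut the orthant into a
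fan $\Sigma_I$. Its cones are exactly the cones
$$\sigma(M,I)=(M\cap I)^{\vee},\qquad M\in{\cal M}.$$
Indeed, a cone of $\Sigma_I$ containing $a$ in its relative interior
is obtained from $M=\{m:\langle m,a\rangle\ge 0\}$. For
$\sigma=\sigma(M,I)$ every element of $\sigma^{\vee}\cap\zz^n$ has a
positive multiple which is a sum of elements of $M\cap I$. Therefore
\begin{equation}
\label{center}
\sigma^{\vee}\cap\zz^n\subset M,\qquad \sigma^{\vee}\cap
M^{\times}=\sigma^{\perp}\cap\zz^n.
\end{equation}
It follows that for $I\subset J$ the cone $\sigma(M,J)$ lies in
$\sigma(M,I)$ and in no proper face of it. The sets
$${\cal M}_I=\{M\in{\cal M}:\sigma(M,I)\mbox{ is good}\}$$
thus increase with $I$. They are open since $\sigma(M,I)$ depends only
on $M\cap I$. If they cover $\cal M$ then one of them equals $\cal M$,
and the corresponding fan $\Sigma_I$ consists of good cones.

Fix $M$ and consider only those $I$ which contain generators of the
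group $M^{\times}$. By (\ref{center}) all the cones
$\sigma=\sigma(M,I)$ have the same orbit $O=Spec\,R[M^{\times}]$ and
the same dimension $j=rank(\zz^n/M^{\times})$. The closed subsets
$V_{\sigma}$ of the noetherian scheme $YO$ decrease as $I$ grows, so
they are equal to a fixed set $V$ for large $I$. We have to show that
$\delta(\xi)\le\delta(Z)-j$ for $\xi\in V$.

The scheme $T_M=Spec\,R[M]$, which need not be of finite type, is the
inverse limit of the $T_{\sigma}$. It contains $O$ as the zero scheme
of the monomials $w^m$, $m\in M-M^{\times}$. Since $\xi$ lies in the
closure of $Z$ in every $YT_{\sigma}$, it lies in the closure of $Z$
in $YT_M$. So it is a specialization in $YT_M$ of a generic point
$\eta$ of $Z$. Choose a valuation ring of $k(\eta)$ which realizes
this specialization. The value of $w^m$ is zero for $m\in M^{\times}$
and positive for $m\in M-M^{\times}$. Hence the value group contains
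$\zz^n/M^{\times}$. The valuation ring dominates the local ring at
$\xi$ of the closure of $\eta$ in $YT_{\sigma}$, which is a noetherian
domain of Krull dimension $\delta(\eta)-\delta(\xi)$. By Abhyankar's
inequality \cite[Th. 1]{Abh} the rational rank of the value group is
at most this dimension. Thus $j\le\delta(Z)-\delta(\xi)$.
\end{proof}
Let $\gm^n$ act on $Y\A^nT_{\Sigma}$ by
$g\cdot(y,p,w)=(y,g^{-1}p,gw)$. Here and below products of $n$-tuples
are taken coordinatewise.
\begin{cor}
\label{homog}
Let $Z\subset Y\A^n\gm^n$ be a $\gm^n$-stable closed subset, and let
$\Sigma$ and $\bar Z\subset Y\A^nT_{\Sigma}$ be given by Proposition
\ref{toric}. For $\tau\in\Sigma$ let $Z(\tau)\subset Y\A^n$ be the
fiber of $\bar Z$ over the unit section of $O_{\tau}$. Then
$\delta(Z(\tau))\le\delta(Z)-n$. For an algebraically closed field $k$
over $S$, the fiber of $\bar Z$ over any $k$-point of $O_{\tau}$ is
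obtained from $Z(\tau)_k$ by multiplying the coordinates $p_i$ by
elements of $k^*$.
\end{cor}
\begin{proof}
The closure $\bar Z$ is stable under $\gm^n$, because closures commute
with the flat action and projection morphisms. Choose a splitting of
the surjection of split tori $\gm^n\sr O_{\tau}$. The action then
identifies $Z(\tau)O_{\tau}$ with $\bar Z\cap Y\A^nO_{\tau}$, and both
assertions follow.
\end{proof}

\subsection{Subdividing the simplex}
Let $n\ge 1$. The morphisms constructed in this section are defined
over $\zz$, and we use the same names for their base changes to
$S$. For a point $y$ of $\D^n$ let $F_y$ be the smallest face
containing it. Call a morphism $\A^l\sr\D^n$, over $\zz$ or over a
field, {\em even} if its fiber over every point $y$ has dimension at
most $l-\dim F_y$. If $\phi:\A^l\sr\D^n$ is even and $B\subset X\D^n$
is admissible, then treating the open faces one at a time gives
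\begin{equation}
\label{even}
\delta(\phi^{-1}B)\le r+l.
\end{equation}
If $\phi$ is defined over a field $k$ lying over $s\in S$, we get in
the same way $\dim\phi^{-1}(B_k)\le r+l-\delta(s)$.

A {\em generic $m$-simplex} is a morphism $\alpha:\A^N\times\D^m\sr\D^n$
over $\zz$ whose restriction to $\A^N\times G$ is even for every face
$G$ of $\D^m$. We identify $\alpha$ with the simplex obtained by
appending parameters on which it does not depend. The inclusions of
faces, and in particular $Id_{\D^n}$, are generic simplices. Let $K$
be the chain complex freely generated by the generic simplices. For a
face $F$ let $K(F)$ be spanned by those which factor through $F$, and
let $K(\partial)$ be the sum of the $K(F)$ over all $F\ne\D^n$.

For $b\in z_r(X,n)$ and a generic $m$-simplex $\alpha$, Lemma
\ref{pull} and (\ref{even}) give a cycle $\alpha^*b\in
z_{r+N}(X\A^N,m)$. The assignment $\alpha\mapsto\alpha^*b$ commutes
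with the face maps. If $\alpha$ factors through the $i$-th face of
codimension one, then $\alpha^*b$ is a pull-back of $\partial_ib$.
\begin{lemma}
\label{acyclic}
The group $H_n(K/K(\partial))$ is generated by the class of
$Id_{\D^n}$.
\end{lemma}
\begin{proof}
We first show that $K(F)$ has the homology of a point. Take finitely
many simplices of $K(F)$, all with parameters in $\A^N$, and introduce
a new parameter $v$ ranging over the affine space $F$. For one of
these simplices $\alpha$ consider the homotopy
$$(1-t)\alpha+tv:\ \A^N\times F\times\D^m\times\af\sr F.$$
Let $G\subset\D^m\times\af$ be a face of one of the simplices of the
standard prism decomposition. We claim that the homotopy is even on
$\A^N\times F\times G$. Where $t\ne 0$ one can solve for $v$, so there
the fibers have dimension at most $N+\dim G$. This is enough since
$F_y\subset F$. The locus $t=0$ in $G$ embeds into the projection of
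$G$ to $\D^m$, which is a face of dimension at most $\dim G$. There
the required bound holds because $\alpha$ is generic. Thus the prism
operator takes values in $K(F)$. It deforms the given simplices to the
constant simplices $v$, which span the chain complex of a point.

The complexes $K(F)$ are spanned by subsets of a basis of $K$, and
$K(F)\cap K(F')=K(F\cap F')$. By Mayer--Vietoris and induction, the
simplicial chain complex of any union of faces maps
quasi-isomorphically to the sum of the corresponding complexes
$K(F)$. Apply this to $\D^n$ and to its boundary.
\end{proof}
The faces of the cube $\A^n$ are obtained by setting some of the
coordinates $y_i$ equal to $0$ or $1$. Define $\kappa:\A^n\sr\D^n$ by
$$\kappa(y)=(1-y_1,\ y_1(1-y_2),\ \dots,\ y_1\cdots y_{n-1}(1-y_n),\
y_1\cdots y_n).$$
It takes every proper face of the cube into a proper face of $\D^n$.
\begin{lemma}
\label{kappa}
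The restriction of $\kappa$ to any face of the cube is even.
\end{lemma}
\begin{proof}
A face is a union of cells, on each of which every $y_i$ is either
$0$, or $1$, or free and different from $0$ and $1$. Fix a cell. Let
$j$ be the first index with $y_j=0$, or $j=n+1$ if there is none. For
$y$ in the cell, $\dim F_{\kappa(y)}$ is the number of free $y_i$ with
$i<j$. These coordinates are determined by $\kappa(y)=(t_0,\dots,t_n)$
since $y_1\cdots y_i=t_i+\dots+t_n$.
\end{proof}
Let $\Sigma$ be a simplicial fan with support $\rr^n_{\ge
0}$. Reflecting it in the coordinate hyperplanes we get a complete
simplicial fan $\wt\Sigma$. Consider a maximal cone of $\wt\Sigma$
together with an ordering $a^1,\dots,a^n$ of its primitive
generators. Put $\ep_i=0$ if the $i$-th coordinate is non-negative on
this cone and $\ep_i=1$ otherwise. In terms of the barycentric
coordinates $t_0,\dots,t_n$ on $\D^n$ put
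$$u_j=t_0+\dots+t_{j-1},\qquad w_i(u)=\prod_{j=1}^n u_j^{|a^j_i|}.$$
We use $u=(u_1,\dots,u_n)$ as coordinates on $\D^n$ and define a
simplex with parameters $c\in\A^n$ by
\begin{equation}
\label{theta}
\theta(c,u)=\kappa(\ep+(c-\ep)w(u)).
\end{equation}
The vectors $(|a^j_1|,\dots,|a^j_n|)$ generate a cone of
$\Sigma$. Hence $u\mapsto w(u)$ extends from the torus $u_1\cdots
u_n\ne 0$ to a morphism
$$\bar w:\D^n\sr T_{\Sigma}.$$
Let $sgn(\theta)$ be the sign of $\det(a^1,\dots,a^n)$, and let
$$\gamma_{\Sigma}=\sum sgn(\theta)\,\theta$$
be the sum over all maximal cones and all orderings. One should think
of $c$ as the center of this subdivision.
\begin{proposition}
\label{subdiv}
\begin{enumerate}
\item For every geometric point $u$ of $\D^n$ the morphism
$c\mapsto\theta(c,u)$ is even. In particular $\theta$ is a generic
simplex.
\item The chain $\gamma_{\Sigma}$ is a cycle in $K/K(\partial)$,
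homologous to $\pm Id_{\D^n}$.
\end{enumerate}
\end{proposition}
\begin{proof}
For fixed $u$ the map $c\mapsto\ep+(c-\ep)w(u)$ is an affine-linear
surjection onto a face of the cube. So (1) follows from Lemma
\ref{kappa}.

On the face $t_0=0$ we have $u_1=0$, so some $w_i$ vanishes and this
face of $\theta$ lies in $K(\partial)$. On the face $t_j=0$ with
$0<j<n$ we have $u_j=u_{j+1}$. It cancels against the same face of the
term obtained by interchanging $a^j$ and $a^{j+1}$. On the face
$t_n=0$ we have $u_n=1$. The cone generated by $a^1,\dots,a^{n-1}$
lies in exactly two maximal cones, and they give terms of opposite
signs. These terms have the same $w(u)$ on this face. If their values
of $\ep_i$ differ then $a_i^j=0$ for all $j<n$, so that $w_i=1$ and
$\ep_i+(c_i-\ep_i)w_i=c_i$ for both. Hence these faces cancel as well,
and $\gamma_{\Sigma}$ is a cycle modulo $K(\partial)$.

By Lemma \ref{acyclic} its class is $m\cdot Id$ for an integer $m$. To
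find $m$ set all parameters equal to $1/2$ and restrict all simplices
to the standard real simplices. For an interior point $y_0$ of the
real $n$-simplex this gives a homomorphism
$$H_n(K/K(\partial))\sr H_n(\D^n(\rr),\D^n(\rr)-\{y_0\})=\zz$$
which takes $Id$ to a generator. The map $\kappa$ is a homeomorphism
from $(0,1)^n$ onto the interior of the real simplex. Identify $(0,1)$
with $\rr$ by the function equal to $-\log(2y)$ for $y\le 1/2$ and to
$\log(2-2y)$ for $y\ge 1/2$. Then on the set $0<u_1\le\dots\le u_n\le
1$ the map $\theta$ becomes
$$u\mapsto\sum_j(-\log u_j)\,a^j,$$
while the points with $u_1=0$ go to the boundary. These maps are
homeomorphisms onto the maximal cones of the barycentric subdivision
of $\wt\Sigma$. A general $y_0$ therefore has exactly one preimage,
and the local degree there is $\pm 1$. Thus $m=\pm 1$.
\end{proof}
\begin{cor}
\label{dense}
Let $b\in z_r(X,n)$ and let $\theta$ be a term of $\gamma_{\Sigma}$.
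The fiber of $\theta^{-1}|b|\subset X\A^n\D^n$ over a point of $\D^n$
lying over $s$ has dimension at most $r+n-\delta(s)$. The locus
$u_1\cdots u_n\ne 0$ is dense in $\theta^{-1}|b|$.
\end{cor}
\begin{proof}
The first assertion follows from Proposition \ref{subdiv}(1). It
implies that $\delta\le r+2n-1$ on the locus $u_1\cdots u_n=0$,
whereas all components of $\theta^{-1}|b|$ have dimension $r+2n$ by
Lemma \ref{pull}.
\end{proof}

\subsection{Moving lemma and comparison theorem}
\begin{theorem}
\label{main}
For every separated scheme $X$ of finite type over $S$ and every
$r\in\zz$ the inclusion $z_r^{th}(X,*)\sr z_r(X,*)$ is a
quasi-isomorphism.
\end{theorem}
\begin{proof}
Put $P(X)=z_r(X,*)/z_r^{th}(X,*)$. It depends only on $X_{red}$. By
noetherian induction we may assume that $P(Y)$ is acyclic for all
closed subsets $Y\ne X$. If $X$ is the union of two such subsets $Y_1$
and $Y_2$, we conclude by the exact sequence
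$$0\sr P(Y_1\cap Y_2)\sr P(Y_1)\oplus P(Y_2)\sr P(X)\sr 0.$$
So let $X$ be integral. The kernel of $P(X)\sr Q(X)$ is the filtered
union of the $P(Y)$, and it remains to prove that $Q(X)$ is acyclic.

Since $Q(X)$ is a simplicial abelian group, a class in $H_n(Q(X))$ is
represented by a cycle $b\in z_r(X,n)$ all of whose faces
$\partial_ib$ are negligible. For $n=0$ every cycle is thin, so let
$n\ge 1$. The inverse image of a thin subset under a generic simplex
is thin, because its fibers are base changes of the original
ones. Hence $\alpha^*b$ is negligible for $\alpha\in K(\partial)$. By
Proposition \ref{subdiv}, for any $\Sigma$ the cycles
$\gamma_{\Sigma}^*b$ and $\pm b$ become homologous in $Q(X,\La)$ when
$\La$ is large enough. In view of Proposition \ref{inj} it suffices to
find $\Sigma$ and $\La$ such that $\gamma_{\Sigma}^*b$ is a boundary
in $Q(X,\La)$.

We first choose the fan. By Chow's lemma there are an integral locally
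closed subscheme $X'$ of a projective space ${\bf P}^l$ and a proper
morphism $X'\sr X$ which is an isomorphism over a dense open subset
$U_0$. Put $Y=X'\af$, with coordinate $q$ on $\af$. Let $Z\subset
Y\A^n\gm^n$ be the closure of the union over $\ep\in\{0,1\}^n$ of the
sets
$$\{(x,q,p,w):\ x\in U_0,\ q\ne 0,\ (x,\kappa(\ep+wp/q))\in|b|\}.$$
Each of these sets is isomorphic to an open subset of
$(\kappa^{-1}|b|)\gm^{n+1}$. Thus $\delta(Z)\le r+2n+1$ by Lemma
\ref{kappa} and (\ref{even}). The set $Z$ is stable under $\gm^n$. Let
$\Sigma$, $\bar Z$ and $Z(\tau)\subset X'\A^{1+n}$ be as in Corollary
\ref{homog}, so that
\begin{equation}
\label{ztau}
\delta(Z(\tau))\le r+n+1.
\end{equation}
The sets $Z$, $\bar Z$ and $Z(\tau)$ are also stable under
multiplication of $(q,p)$ by a common unit. For a line bundle $L$ on
$X'$ we may therefore let $q,p_1,\dots,p_n$ take values in $L$: the
condition of lying in $\bar Z$ or in $Z(\tau)$ does not depend on the
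choice of a local trivialization. We keep the same notation for these
twisted sets.

Next we choose the center. Put $\nu=\delta(S)+n+2$. By homogeneous
prime avoidance there is a form $g_0$ on ${\bf P}^l$, of some degree
$\mu\ge\nu$, which vanishes neither at the generic point of $X'$ nor
at the image of any generic point of any $Z(\tau)$. By (\ref{ztau}),
\begin{equation}
\label{pole}
\delta(Z(\tau)\cap\{g_0=0\})\le r+n.
\end{equation}
Put $L={\cal O}(\mu)$ and $U=U_0\cap\{g_0\ne 0\}$. Let $\La=\A^N$ be
the space of pairs $(c,g)$, where $c\in\A^n$ and $g=(g_1,\dots,g_n)$
is an $n$-tuple of forms of degree $\mu$. For a term $\theta$ of
$\gamma_{\Sigma}$ define
$$\Phi_{\theta}:U\La\D^n\af\sr U\D^n,\qquad (x,c,g,u,t)\mapsto
\Bigl(x,\ \theta\Bigl(c+t\,\frac{g(x)}{g_0(x)},\,u\Bigr)\Bigr).$$
For a closed subset $B\subset|b|$ let $W_{\theta}(B)$ be the closure
of $\Phi_{\theta}^{-1}(B)$ in $X\La\D^n\af$. We regard $\theta$ as a
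simplex with parameters in $\La$.
\begin{lemma}
\label{key}
There is a constructible subset $W\subset X\La\D^n\af$ with the
following properties, in which $s$ denotes the image in $S$ of the
point under consideration.
\begin{enumerate}
\item For every closed $B\subset|b|$ one has
$W_{\theta}(B)\subset(\theta^{-1}(B)\times\{0\})\cup W$.
\item The fiber of $W$ over any point of $\D^n\af$ has dimension at
most $r+N-\delta(s)$.
\item There is a closed subset $E\subset\La$ with $\delta(E)<N$ such
that the fiber of $W$ over any point of $(\La-E)\D^n\af$ has dimension
at most $e(s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the bundle of lines in $L\oplus{\cal O}$ over $X'\af$, with
homogeneous coordinates $[q:\beta]$. Let $\wt X$ be its closed
subscheme $\beta g_0(x)=tq$. It is proper over $X\af$ and is an
isomorphism over $U\af$. Hence $W_{\theta}(B)$ is the image of the
closure $\wt W(B)$ of $\Phi_{\theta}^{-1}(B)$ in $\wt X\La\D^n$.

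On the open subset $q\ne 0$ of $\wt X$ the functions $tg_i/g_0$ extend
to the regular functions $\beta g_i/q$. So $\Phi_{\theta}$ extends
over this subset to a morphism with values in $X\D^n$. The locus
$\beta=0$ lies in this subset, and on it $t=0$ and $\beta
g_i/q=0$. Therefore the part of $\wt W(B)$ where $\beta=0$ maps into
$\theta^{-1}(B)\times\{0\}$.

On the complement of this locus we set $\beta=1$, so that $q\in L_x$
and $g_0(x)=tq$. Put
\begin{equation}
\label{p}
p=(c-\ep)q+g(x)\in L_x^{\oplus n},
\end{equation}
where $\ep$ is as in (\ref{theta}). Let $\wt W$ be the closed subset
of $\{\beta\ne 0\}\La\D^n$ defined by
$$(x,q,p,\bar w(u))\in\bar Z,$$
and let $W$ be its image in $X\La\D^n\af$. If $x\in U$ and $t\ne 0$
then $q\ne 0$ and
$$\Phi_{\theta}(x,c,g,u,t)=(x,\kappa(\ep+w(u)p/q)).$$
So the points of $\Phi_{\theta}^{-1}|b|$ with $tu_1\cdots u_n\ne 0$
lie in $\wt W$. The substitution $c\mapsto c+tg/g_0$ identifies
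$\Phi_{\theta}^{-1}|b|$ with the product of $\af$ and the part of
$\theta^{-1}|b|$ over $U$. By Corollary \ref{dense} these points are
therefore dense in $\Phi_{\theta}^{-1}|b|$. Thus the part of $\wt
W(B)\subset\wt W(|b|)$ where $\beta\ne 0$ lies in $\wt W$. This proves
(1).

Let $(u,t)$ be a point of $\D^n\af$ with values in an algebraically
closed field $k$ over $s$. Consider the closed subset
$$H=\{(x,q,p):\ (x,q,p,\bar w(u))\in\bar Z,\ g_0(x)=tq\}$$
of the total space of $L^{\oplus(n+1)}$ over $X'_k$. We claim that
\begin{equation}
\label{H}
\dim H\le r+n-\delta(s).
\end{equation}
By Corollary \ref{homog}, rescaling the $p_i$ identifies $H$ with
$Z(\tau)_k\cap\{g_0=tq\}$ for some $\tau$. An irreducible component
$C$ of $Z(\tau)_k$ has dimension at most $r+n+1-\delta(s)$ by
(\ref{ztau}). If $g_0-tq$ does not vanish identically on $C$, the
intersection has smaller dimension. If it does, then $g_0$ vanishes on
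$C$, since $C$ is stable under scaling of $(q,p)$. In this case $\dim
C\le r+n-\delta(s)$ by (\ref{pole}). This proves (\ref{H}).

For $1\le j\le\nu$ let $I_j$ be the locally closed subset of
$\La_k\times H^j$ formed by a pair $(c,g)$ and $j$ points of $H$ which
satisfy (\ref{p}) and have pairwise distinct images in $X'_k$. A form
of degree $\mu\ge\nu$ can take arbitrarily prescribed values at $j$
distinct points. Hence the non-empty fibers of $I_j\sr H^j$ are affine
subspaces of codimension $nj$ in $\La_k$, and (\ref{H}) gives
\begin{equation}
\label{I}
\dim I_j\le N+j(r-\delta(s)).
\end{equation}
The fiber of $\wt W$ over $(u,t)$ is $I_1$. This proves (2).

Call a point of $\La\D^n\af$ bad if the fiber of $W$ over it has
dimension greater than $e(s)$. Suppose that the $k$-point $(c,g,u,t)$
is bad. Then the fiber of $\wt W$ over it has a component whose image
in $X'_k$ has dimension at least $e(s)+1\ge 1$. A general $\nu$-tuple
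of points of this component has distinct images in $X'_k$. So the
fiber of $I_{\nu}$ over $(c,g)$ has dimension at least
$\nu(e(s)+1)$. By (\ref{I}), for fixed $(u,t)$ such pairs $(c,g)$ lie
in a subset of $\La_k$ of dimension at most
$$N+\nu(r-\delta(s))-\nu(e(s)+1)\le N-\nu.$$
Consequently every bad point $\xi$ satisfies
$$\delta(\xi)\le\delta(S)+(n+1)+(N-\nu)<N.$$

It remains to see that the bad points lie in the closure of finitely
many of them. For $m\ge 0$ let $E_m$ be the set of points of
$\La\D^n\af$ over which the fiber of $W$ has dimension greater than
$m$. It is constructible, and empty for large $m$. A bad point over
$s$ lies in $E_{e(s)}$. It is therefore a specialization of a generic
point $\eta$ of the closure of $E_{e(s)}$, and $\eta\in E_{e(s)}$. The
image $s'$ of $\eta$ in $S$ specializes to $s$, so $e(s')\le e(s)$ and
$\eta$ is bad. Only finitely many points $\eta$ occur in this way. The
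closure $E$ of their images in $\La$ satisfies (3).
\end{proof}
By Corollary \ref{dense} and parts (1), (2) of the lemma, the fibers
of $W_{\theta}(|b|)$ over $\D^n\af$ have dimension at most
$r+N-\delta(s)$. Let $\psi:\D^m\sr\D^n\af$ be an affine-linear closed
embedding. Then $\psi^{-1}W_{\theta}(|b|)$ is admissible. Hence the
cycle $(\Phi_{\theta}\psi)^*b$ on $U\La\D^m$ is defined, and its
closure is an element
$$b(\theta,\psi)\in z_{r+N}(X\La,m).$$
By Lemma \ref{pull} the assignment $\psi\mapsto b(\theta,\psi)$
commutes with the face maps over $U$. It therefore commutes with them
in $Q(X,\La)$, where cycles supported over $X-U$ vanish. Let
$\psi_0,\dots,\psi_n:\D^{n+1}\sr\D^n\af$ be the standard prism
decomposition, and put
$$h=\sum_{\theta}sgn(\theta)\sum_{j=0}^n(-1)^j\,b(\theta,\psi_j).$$
In $Q(X,\La)$ the boundary $dh$ is the sum of contributions from the
bottom $t=0$, the top $t=1$ and the sides of the prisms.

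The bottom contributes $-\gamma_{\Sigma}^*b$. The contribution of the
top is thin by parts (1) and (3) of Lemma \ref{key}. The restriction
of $\Phi_{\theta}$ to a side depends only on the corresponding face of
$\theta$. So the sides cancel in pairs as in the proof of Proposition
\ref{subdiv}, except for those over the face $t_0=0$. If $\psi$ is a
simplex in such a side, then $\Phi_{\theta}\psi$ factors through a
face of $\D^n$ of codimension one, say the $i$-th. By Lemma
\ref{pull} the cycle $b(\theta,\psi)$ is then supported in the union
of the sets $\psi^{-1}W_{\theta}(B)$, where $B\subset|b|$ runs through
the components of $\partial_ib$. If $B$ does not dominate $X$ then
neither does $W_{\theta}(B)$. Otherwise $B$ is thin, and then
$\psi^{-1}W_{\theta}(B)$ is thin by parts (1) and (3) of Lemma
\ref{key}. Thus $dh=-\gamma_{\Sigma}^*b$ in $Q(X,\La)$, which
completes the proof of the theorem.
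\end{proof}
\begin{cor}
\label{comparison}
Let $S$ be the spectrum of a Dedekind domain of dimension one and $X$
a proper scheme over $S$. Then $C_*(X)\sr z_0(X,*)$ is a
quasi-isomorphism. In particular $h_n(X)\cong CH_0(X,n)$ for all $n$,
and the same holds with coefficients in any abelian group.
\end{cor}
\begin{proof}
For $r=0$ a thin subset of $X\D^n$ is one which is quasi-finite over
$\D^n$, and since $X$ is proper this means finite over $\D^n$. Finite
morphisms preserve $\delta$, and $\delta(\D^n)=n+1$. So a finite
integral subscheme is an admissible cycle of dimension $n$ exactly
when its image is a divisor meeting the faces properly. Hence
$C_*(X)=z_0^{th}(X,*)$ and Theorem \ref{main} applies. Both complexes
consist of free abelian groups, which gives the last assertion.
\end{proof}
To derive exact sequences for $h_*$ we need localization for Bloch's
complex. It is due to Bloch \cite{Bloch} over a field and to Levine
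\cite{Levine} over a semi-local Dedekind base. We need it over a
global base, so we include the argument, which is theirs combined with
Lemma \ref{spec}.
\begin{lemma}
\label{loc}
For a closed subscheme $Y\subset X$ with complement $U$ the map
$z_r(X,*)/z_r(Y,*)\sr z_r(U,*)$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
The map is injective. Its image consists of the cycles whose closure
is admissible; call such cycles extendable, with or without
parameters. In degree zero all cycles are extendable. Let $n\ge 1$ and
let $b\in z_r(U,n)$ have extendable faces. We have to show that $b$ is
a boundary modulo extendable cycles. Let $Z$ be the closure in
$X\A^n\gm^n$ of the union over $\ep$ of the sets
$$\{(x,p,w):\ x\in U,\ (x,\kappa(\ep+wp))\in|b|\}.$$
Then $\delta(Z)\le r+2n$. Choose $\Sigma$ as in Corollary \ref{homog}.
By Corollary \ref{dense} the closure of $\theta^{-1}|b|$ in
$X\A^n\D^n$ is contained in the set of $(x,c,u)$ with $(x,c-\ep,\bar
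w(u))\in\bar Z$. Its fibers over $\D^n$ thus have dimension at most
$r+n-\delta(s)$, and $\gamma_{\Sigma}^*b$ is extendable. So is
$\alpha^*b$ for $\alpha\in K(\partial)$. By Proposition \ref{subdiv},
after adjoining parameters we have $b=dw+a$ with $a$ extendable. Now
remove the parameters one at a time by Lemma \ref{spec}. Take for
$\Xi$ the images of the generic points of the intersections of the
closure of $|a|$ with the faces. Then $a'$ is again extendable.
\end{proof}
\begin{cor}
\label{sequences}
Let $S$ and $X$ be as in Corollary \ref{comparison}.
\begin{enumerate}
\item Let $f:X'\sr X$ be a proper morphism which is an isomorphism
over the complement of a closed subscheme $Y$, and put
$Y'=f^{-1}(Y)$. Then there is a long exact sequence
$$\dots\sr h_n(Y')\sr h_n(Y)\oplus h_n(X')\sr h_n(X)\sr
h_{n-1}(Y')\sr\dots$$
\item Let $V\subset S$ be an open subscheme of dimension one. Then
there is a long exact sequence
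$$\dots\sr\bigoplus_{s\in S-V}H_n^{Sus}(X_s)\sr h_n(X)\sr
h_n(X_V)\sr\bigoplus_{s\in S-V}H_{n-1}^{Sus}(X_s)\sr\dots$$
where $H^{Sus}_*$ is Suslin homology over $k(s)$ and $h_*(X_V)$ is
formed over the base $V$.
\end{enumerate}
\end{cor}
\begin{proof}
By Lemma \ref{loc} the push-forward $z_0(X',*)/z_0(Y',*)\sr
z_0(X,*)/z_0(Y,*)$ is a quasi-isomorphism. This gives the first
sequence for the groups $CH_0(-,n)$, and Corollary \ref{comparison}
applies to all four schemes. For the second, apply Lemma \ref{loc} to
$X_V\subset X$. Then use Corollary \ref{comparison} for $X$ and $X_s$
over $S$ and for $X_V$ over the affine Dedekind scheme $V$, noting
that $C_*(X_s)$ is the Suslin complex of $X_s$.
\end{proof}

\end{document}
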